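\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\WCT}{\textsc{Weighted Completion Time}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\val}{\mathrm{val}}

\title{Weighted Completion Time, Unrelated Machines,\\ and Balanced Dependent Rounding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider scheduling jobs on unrelated machines so as to minimize the total weighted completion time. How well this problem can be approximated is a long-standing open question. Independent rounding gives the ratio $3/2$, and a sequence of works on strongly negatively correlated rounding has lowered it to $1.36+\epsilon$ [Li, SODA'25]. The ratio $(1+\sqrt2)/2+\epsilon\approx1.207$ is known in the special case of uniform Smith ratios.

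We give a deterministic $1.223$-approximation algorithm for the general problem. We also show that the configuration LP and the standard semidefinite relaxation have integrality gap at most $1.2228$. The algorithm is a dependent rounding procedure whose exchanges are \emph{balanced}. In each step all fractional variables move with the same probability, while every prefix of a machine that contains at least two of them changes its sum with half that probability. Such steps exist by Seymour's theorem on sums of circuits. The analysis uses one explicit potential function and can be checked by hand.
\end{abstract}

\section{Introduction}

This paper is about the scheduling problem known as $R\,\|\sum_j w_jC_j$. We begin with its definition, and then explain its history and its connection with dependent rounding.

We write $[t]=\{1,\dots,t\}$ and $t_+=\max\{t,0\}$. For a vector $w$ and a set $S$ of indices, $w(S)$ stands for $\sum_{j\in S}w_j$.

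\begin{definition}[\WCT]
An instance consists of machines $i\in[m]$, jobs $j\in[n]$, rational weights $w_j>0$, and rational processing times $p_{ij}\ge0$. A schedule assigns every job to one machine and orders the jobs on each machine. The completion time $C_j$ of a job $j$ on machine $i$ is the sum of $p_{ik}$ over $k=j$ and the jobs $k$ that precede $j$ there. The goal is to minimize $\sum_jw_jC_j$.
\end{definition}

Jobs of weight zero can be run last, so excluding them loses nothing. By Smith's rule~\cite{Smith}, it is optimal for machine $i$ to run its jobs in non-decreasing order of $p_{ij}/w_j$. A set $J$ of jobs then costs
\begin{equation}\label{eq:smith}
\cost_i(J)=\sum_{j\in J}w_jp_{ij}+\sum_{j,k\in J:\ j<k}\min\{w_jp_{ik},\,w_kp_{ij}\}.
\end{equation}
Thus only the assignment has to be chosen.

\subsection{Motivation}

We look at the problem first as a question in scheduling, and then as a question about rounding.

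\subsubsection*{Scheduling on Unrelated Machines}

\WCT{} is APX-hard~\cite{HSW}. Assigning the jobs independently, according to the solution of a suitable relaxation, gives the ratio $3/2$~\cite{SS,Skutella}. Improving this ratio was among the open problems of Schuurman and Woeginger~\cite{SW}. Bansal, Srinivasan and Svensson~\cite{BSS} obtained the first improvement by making certain groups of jobs strongly negatively correlated. Later algorithms refined both the groups and the rounding (see Table~\ref{tab:history}). To the best of our knowledge, the best ratio so far is $1.36+\epsilon$, due to Li~\cite{Li25}, with a computer-assisted proof.

\begin{table}[t]
\centering\small
\begin{tabular}{l|l|l}
ratio & relaxation & reference\\\hline
$3/2$ & convex quadratic program & Sethuraman and Squillante~\cite{SS}, Skutella~\cite{Skutella}\\
$3/2-\Omega(1)$ & semidefinite program & Bansal, Srinivasan and Svensson~\cite{BSS}\\
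$3/2-1/6000$ & time-indexed LP & Li~\cite{Li17}\\
$1.488$ & time-indexed LP & Im and Shadloo~\cite{IS}\\
$1.45$ & time-indexed LP & Im and Li~\cite{IL}\\
$1.398$ & semidefinite program & Harris~\cite{Harris}\\
$1.36+\epsilon$ & configuration LP & Li~\cite{Li25}\\
$\mathbf{1.223}$ & configuration LP & this paper
\end{tabular}
\caption{Approximation ratios for \WCT.}\label{tab:history}
\end{table}

Kalaitzis, Svensson and Tarnawski~\cite{KST} studied \emph{uniform Smith ratios}, where all jobs allowed on a machine have the same ratio $p_{ij}/w_j$. For this case they obtained $(1+\sqrt2)/2+\epsilon\approx1.207$. They also showed that the integrality gap of the configuration LP is at least $1.08$. With uniform ratios the order of the jobs is irrelevant, so there is only one load to control on each machine. In general there are many, as we explain next.

\subsubsection*{\WCT{} as a Problem about Prefixes}

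For each machine $i$, list the jobs in non-increasing order of $p_{ij}/w_j$, with ties broken once and for all. Let $\rho_{i1}\ge\dots\ge\rho_{in}$ be the sorted ratios, and put $\rho_{i,n+1}=0$. The set $S_{i\ell}$ of the first $\ell$ jobs of the list is called a \emph{prefix} of machine $i$. With $\lambda_{i\ell}=(\rho_{i\ell}-\rho_{i,\ell+1})/2\ge0$ we have
\begin{equation}\label{eq:prefix}
\cost_i(J)=\sum_{\ell=1}^n\lambda_{i\ell}\Big(w(J\cap S_{i\ell})^2+\sum_{j\in J\cap S_{i\ell}}w_j^2\Big).
\end{equation}
Indeed, on the right a job $j$ contributes $w_j^2\cdot p_{ij}/w_j$, and a pair $j<k$ contributes $w_jw_k\min\{p_{ij}/w_j,p_{ik}/w_k\}$, as in~\eqref{eq:smith}. The decomposition into prefixes comes from~\cite{BSS}. Letting the weights play the role of sizes, so that the size of a job does not depend on the machine, is an idea of Li~\cite{Li25}.

By~\eqref{eq:prefix}, a rounding that preserves marginals should keep the variance of the weight of every prefix small. The two examples below show why this matters and what limits it.

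\begin{example}[Independent rounding]
Take $n$ machines and $n$ jobs with all $w_j=p_{ij}=1$. The optimum pays $1$ per machine. If each job picks a machine uniformly and independently, then each machine pays $1+\binom n2/n^2\to3/2$ in expectation.
\end{example}

\begin{example}[Prefixes cannot all be preserved]\label{ex:half}
Suppose three jobs are fractionally assigned to a machine. Whenever the share of the third job changes, so does the total share of the first two jobs or that of all three. Hence, if a step moves every fractional variable with probability $\theta$, it changes one of these two prefixes with probability at least $\theta/2$.
\end{example}

\subsection{Our Results and Techniques}

Our main result is a $1.223$-approximation algorithm for \WCT. We first give a randomized rounding with ratio $1.2228$ (Theorem~\ref{thm:round}), and then derandomize it (Theorem~\ref{thm:main}). This brings the general problem within $0.016$ of the ratio of~\cite{KST} for uniform Smith ratios.

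Our rounding resembles the approach of Byrka, Skowron and Sornat~\cite{ByrkaSS} to harmonic $k$-median. They round an LP solution by the sum-preserving exchanges of Srinivasan~\cite{Srinivasan}, and they analyze each client through the prefixes of that client's own ordering of the facilities. Their key observation is that the choice of exchanges matters. Every choice gives negative correlation, but exchanges organized along a tree give the stronger control of prefixes that their analysis needs.

The choice of exchanges also matters in scheduling, with machines in place of clients. We attach the fractional variables to a tree whose edges correspond to prefixes, and we route the exchanges through this tree. The property we obtain is different from the negative association used in~\cite{ByrkaSS}. We show that the bound of Example~\ref{ex:half} can be met on all machines at once: every fractional variable moves with the same probability $\theta$, and every prefix with at least two fractional variables moves with probability $\theta/2$ (Lemma~\ref{lem:step}). A potential function turns this property of one step into a bound on the final variance of each prefix (Lemma~\ref{lem:drift}). These two lemmas are the new part of the paper. Unlike~\cite{Li25}, we do not divide the jobs into classes by size.

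Several other ingredients are borrowed. Rounding along cycles goes back to Gandhi et al.~\cite{GKPS}, and Li~\cite{Li25} uses exchanges that preserve volume. Knuth~\cite{Knuth} controls the prefix sums of two orderings by a network flow. Random walks in which all live variables move at the same rate appear in discrepancy theory, for example in~\cite{BDG}. Lower bounds like our Lemma~\ref{lem:lower} are used in~\cite{BSS,KST,Harris,Li25}.

The proofs rely on three published results, stated as Theorems~\ref{thm:SW}, \ref{thm:seymour} and~\ref{thm:GLS}. The rounding step is constructed in Appendix~\ref{app:step}, and the elementary inequalities are proved in Appendix~\ref{app:lemmas}.

\section{\WCT:\\ a 1.2228-approximate Rounding Algorithm}\label{sec:main}

Throughout the paper $\alpha=1.2228$. The two relaxations in the following statements are defined below.

\begin{theorem}\label{thm:round}
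There is a randomized algorithm, running in expected polynomial time, that rounds any feasible solution of the configuration LP or of the semidefinite relaxation to a schedule. It preserves the marginal probabilities of the assignment. The expected cost of each machine is at most $\alpha$ times its cost in the relaxation.
\end{theorem}

\begin{corollary}
Both relaxations of \WCT{} have integrality gap at most $1.2228$.
\end{corollary}

The configuration LP has a variable $z_{iJ}\ge0$ for each machine $i$ and each set $J\subseteq[n]$:
\begin{align}
\min\quad&\sum_{i}\sum_{J}z_{iJ}\,\cost_i(J)\label{eq:lp1}\\
&\sum_Jz_{iJ}=1&&\forall i\in[m],\label{eq:lp2}\\
&\sum_i\sum_{J\ni j}z_{iJ}=1&&\forall j\in[n].\label{eq:lp3}
\end{align}
By~\eqref{eq:lp2}, each machine chooses a distribution over sets of jobs. By~\eqref{eq:lp3}, each job is scheduled once in expectation.

\begin{theorem}[Sviridenko and Wiese~\cite{SvW}]\label{thm:SW}
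For every fixed $\epsilon>0$, a feasible solution of \eqref{eq:lp1}--\eqref{eq:lp3} whose value is at most $1+\epsilon$ times the optimum can be computed in polynomial time.
\end{theorem}

We need only the first two moments of these distributions. Let $\chi_J$ be the indicator vector of $J$. Put $x_{ij}=\sum_{J\ni j}z_{iJ}$ and $M^i=\sum_Jz_{iJ}(1,\chi_J)(1,\chi_J)^{\top}$, with rows and columns indexed by $\{0\}\cup[n]$. Then
\begin{equation}\label{eq:sdp}
M^i\succeq0,\qquad M^i_{jk}\ge0,\qquad M^i_{00}=1,\qquad M^i_{0j}=M^i_{jj}=x_{ij},\qquad\sum_ix_{ij}=1 .
\end{equation}
By~\eqref{eq:prefix}, machine $i$ contributes to the objective the amount
\begin{equation}\label{eq:val}
\val_i=\sum_{\ell}\lambda_{i\ell}(T_{i\ell}+Q_{i\ell}),\qquad
T_{i\ell}=\sum_{j,k\in S_{i\ell}}w_jw_kM^i_{jk},\qquad
Q_{i\ell}=\sum_{j\in S_{i\ell}}x_{ij}w_j^2 .
\end{equation}
Minimizing $\val=\sum_i\val_i$ subject to~\eqref{eq:sdp} is the semidefinite relaxation of~\cite{BSS}. From now on we use only \eqref{eq:sdp} and~\eqref{eq:val}, so the argument covers both relaxations.

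The algorithm moves weight between machines. A \emph{state} is a matrix $y\ge0$ with $\sum_iy_{ij}=w_j$ for every job $j$. An entry is \emph{fractional} if $0<y_{ij}<w_j$. A state without fractional entries is an assignment of jobs to machines.

\begin{lemma}[Balanced step]\label{lem:step}
Let $y$ be a state that has a fractional entry, and let $\delta$ be its smallest fractional entry. In polynomial time one can compute a number $\theta\ge1/(mn)$ and a distribution over polynomially many states $y'$ such that:
\begin{enumerate}
\item[(i)] Entries that are not fractional do not change.
\item[(ii)] Each fractional entry changes by $+\delta$ with probability $\theta/2$, changes by $-\delta$ with probability $\theta/2$, and otherwise does not change.
\item[(iii)] If a prefix $S$ of machine $i$ contains at least two jobs $j$ with $y_{ij}$ fractional, then $\sum_{j\in S}y_{ij}$ changes by $+\delta$ with probability $\theta/4$, changes by $-\delta$ with probability $\theta/4$, and otherwise does not change.
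\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:step}. Our algorithm, \emph{balanced dependent rounding}, starts from the state $y^0_{ij}=w_jx_{ij}$ and applies the step of Lemma~\ref{lem:step} until no entry is fractional. It then orders each machine by Smith's rule.

\subsection{Analysis of the Algorithm}

The number of fractional entries never grows. In each step the smallest of them becomes zero with probability at least $1/(2mn)$. So the expected number of steps is at most $2(mn)^2$. A common denominator of the entries of $y^0$ remains a common denominator throughout, so all numbers have polynomial length. Every entry is a bounded martingale. Hence the final state $Y$ satisfies $\E Y_{ij}=w_jx_{ij}$, that is, job $j$ goes to machine $i$ with probability $x_{ij}$.

Now fix a machine $i$ and a prefix $S=S_{i\ell}$, and drop the indices $i$ and $\ell$. By \eqref{eq:prefix} and~\eqref{eq:val}, it suffices to prove
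\begin{equation}\label{eq:goal}
\E\big[Y(S)^2\big]+Q\le\alpha\,(T+Q).
\end{equation}
Let $L=y^0(S)$. If $L=0$, then $Y(S)=0$ and~\eqref{eq:goal} is clear. Otherwise we measure all weights, all entries and $\delta$ in units of $L$. Inequality~\eqref{eq:goal} and properties (i)--(iii) are invariant under this scaling, so we may assume
\[
\sum_{j\in S}x_jw_j=1 .
\]
We first bound the relaxation from below.

\begin{lemma}\label{lem:lower}
For every $h\ge0$ we have $T\ge2h-h^2+\sum_{j\in S}x_j(w_j-h)_+^2$.
\end{lemma}

\begin{proof}
All sums are over $S$. Let $b_j=\min\{w_j,h\}$. Evaluate the quadratic form of $M$ on the vector that has $-h$ in coordinate $0$, has $b_j$ in each coordinate $j\in S$, and is zero elsewhere. This gives $\sum_{j,k}b_jb_kM_{jk}\ge2h\sum_jx_jb_j-h^2$. Since the entries of $M$ are nonnegative,
\[
T\ge\sum_{j,k}b_jb_kM_{jk}+\sum_jx_j(w_j^2-b_j^2)\ge\sum_jx_j\big(w_j^2-b_j^2+2hb_j\big)-h^2 .
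\]
Finally, $w_j^2-b_j^2+2hb_j=2hw_j+(w_j-h)_+^2$ and $\sum_jx_jw_j=1$.
\end{proof}

To bound the algorithm from above we use the constants
\[
c=0.65,\qquad\tau=0.795,\qquad\gamma=0.183,\qquad h=0.82,
\]
and two functions on $[0,\infty)$:
\[
H(t)=\begin{cases}\dfrac{t^3}{6c}&\text{if }t\le c,\\[8pt]\dfrac{t^2}2-\dfrac{ct}2+\dfrac{c^2}6&\text{if }t\ge c,\end{cases}
\qquad\qquad
G(t)=\gamma-\frac{(c-t)_+^3}{3c}.
\]
Thus $H(0)=H'(0)=0$ and $H''(t)=\min\{1,t/c\}$. The function $G$ is non-decreasing, and $0<\gamma-c^2/3\le G\le\gamma$. Expanding the cube shows that
\begin{equation}\label{eq:GH}
G(t)=2H(t)-t^2+ct+\gamma-c^2/3\qquad\text{for all }t\ge0 .
\end{equation}
The constants are chosen to satisfy the next lemma, which is proved in Appendix~\ref{app:lemmas}.

\begin{lemma}\label{lem:num}
For all $t\ge0$:
\begin{enumerate}
\item[(a)] $G(t)-H(t)\ge\tau t-t^2$;
\item[(b)] $\max\{t^2-\tau t,\ H(t)\}\le(\alpha-1)t^2+\alpha(t-h)_+^2$;
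\item[(c)] $1+\gamma\le\alpha(2h-h^2)$.
\end{enumerate}
\end{lemma}

For $j\in S$ let $a_j=\max\{w_j-\tau,\ H(w_j)/w_j\}$. For a state $y$ and a set $F\subseteq S$ let
\[
V(F,y)=G\big(y(F)\big)+\sum_{j\in F}\big(a_jy_j-H(y_j)\big).
\]
Let $F_y$ be the set of jobs $j\in S$ for which $y_j$ is fractional. The potential of the prefix is
\[
\Phi(y)=y(S)^2+\begin{cases}\sum_{j\in F_y}y_j(w_j-y_j)&\text{if }|F_y|\le1,\\[2pt]V(F_y,y)&\text{if }|F_y|\ge2.\end{cases}
\]
The second term is a budget for the variance still to come. When at most one fractional entry is left, it equals that variance. For the final state we have $\Phi(Y)=Y(S)^2$.

\begin{lemma}\label{lem:dom}
If $F_y\subseteq F\subseteq S$, then $0\le\Phi(y)\le y(S)^2+V(F,y)$.
\end{lemma}

\begin{proof}
The function $H$ is convex and $H(0)=0$, so $H(y_j)\le y_jH(w_j)/w_j\le a_jy_j$. Also, $G$ is positive and non-decreasing. Therefore $V(F,y)$ is nonnegative and does not decrease when $F$ grows. This gives $\Phi\ge0$, and it reduces the upper bound to the case $F=F_y$. That case is immediate unless $F_y=\{j\}$ for some $j$. Then Lemma~\ref{lem:num}(a) gives
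\[
V(\{j\},y)\ge G(y_j)-H(y_j)+(w_j-\tau)y_j\ge y_j(w_j-y_j).\qedhere
\]
\end{proof}

The next lemma is where we use that the step is balanced.

\begin{lemma}\label{lem:drift}
If $y'$ is obtained from $y$ by the step of Lemma~\ref{lem:step}, then $\E\,\Phi(y')\le\Phi(y)$.
\end{lemma}

\begin{proof}
Let $F=F_y$. By property~(i), $F_{y'}\subseteq F$. If $F$ is empty, nothing changes. If $F=\{j\}$, then $y_j$ is the only entry of the prefix that can change. The expression $y(S)^2+y_j(w_j-y_j)$ is affine in $y_j$, and it equals $\Phi$ for all $y_j\in[0,w_j]$. So the expectation of $\Phi$ is preserved.

Suppose $|F|\ge2$, and let $A=y(F)$. For a function $f$ and $t\ge\delta$ write
\[
\Delta f(t)=\tfrac12\big(f(t+\delta)+f(t-\delta)\big)-f(t).
\]
The sums $y(F)$ and $y(S)$ change by the same amount. By properties (ii) and~(iii),
\begin{align*}
\E\big[y'(S)^2\big]-y(S)^2&=\tfrac\theta2\,\delta^2,\\
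\E\,G\big(y'(F)\big)-G(A)&=\tfrac\theta2\,\Delta G(A)\overset{\eqref{eq:GH}}{=}\theta\,\Delta H(A)-\tfrac\theta2\,\delta^2,\\
\E\big[a_jy'_j-H(y'_j)\big]-\big(a_jy_j-H(y_j)\big)&=-\theta\,\Delta H(y_j)\qquad\text{for }j\in F.
\end{align*}
Lemma~\ref{lem:dom} gives $\Phi(y')\le y'(S)^2+V(F,y')$. Adding the identities above, we obtain
\[
\E\,\Phi(y')-\Phi(y)\le\theta\Big(\Delta H(A)-\sum_{j\in F}\Delta H(y_j)\Big).
\]
Every $y_j$ with $j\in F$ is at least $\delta$, and $\Delta H$ is subadditive on $[\delta,\infty)$ by Lemma~\ref{lem:subadd} in Appendix~\ref{app:lemmas}. So the right-hand side is at most zero.
\end{proof}

It remains to evaluate the potential at the start. We apply Lemma~\ref{lem:dom} with $F=S$, and use $G\le\gamma$ and $H\ge0$:
\begin{align}
\Phi(y^0)+Q&\le1+\gamma+\sum_{j\in S}x_jw_ja_j+Q\notag\\
&\le\alpha\Big(2h-h^2+\sum_{j\in S}x_j(w_j-h)_+^2+Q\Big)&&\text{by Lemma~\ref{lem:num}(b),(c)}\notag\\
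&\le\alpha\,(T+Q)&&\text{by Lemma~\ref{lem:lower}.}\label{eq:start}
\end{align}
By Lemma~\ref{lem:drift}, the potential is a supermartingale. It is bounded, and the algorithm stops with probability one. Hence $\E[Y(S)^2]=\E\,\Phi(Y)\le\Phi(y^0)$. Together with~\eqref{eq:start} this proves~\eqref{eq:goal}, and so Theorem~\ref{thm:round}.

\section{\WCT{} without Randomization}\label{sec:det}

The potential is explicit and each step has polynomially many outcomes, so we can always take the best outcome. To guarantee progress, we add a small charge for every fractional entry.

\begin{theorem}\label{thm:main}
\WCT{} has a deterministic polynomial-time $1.223$-approximation algorithm.
\end{theorem}

\begin{proof}
Let $\epsilon=10^{-5}$, and compute a solution of the configuration LP by Theorem~\ref{thm:SW}. Let $\val$ be its value. If $\val=0$, then every job has a machine on which its processing time is zero, and we assign it there. So assume $\val>0$.

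For each prefix $S_{i\ell}$, let $\Phi_{i\ell}$ be its potential in the original units. This is $L^2$ times the function $\Phi$ of Section~\ref{sec:main}, or zero if $L=0$. Let $N(y)$ be the number of fractional entries of $y$, and define
\[
\Psi(y)=\sum_{i,\ell}\lambda_{i\ell}\Big(\Phi_{i\ell}(y)+\sum_{j\in S_{i\ell}}w_jy_{ij}\Big)+\frac{\epsilon\cdot\val}{mn}\,N(y).
\]
This function is nonnegative, and it can be evaluated exactly in polynomial time. By~\eqref{eq:prefix}, it equals the cost of $y$ when $y$ is an assignment. By~\eqref{eq:start}, $\Psi(y^0)\le(\alpha+\epsilon)\val$.

Consider one balanced step. In expectation, the terms $\Phi_{i\ell}$ do not increase, the linear terms do not change, and $N$ decreases by at least $1/(2mn)$. So some outcome of the step lowers $\Psi$ by at least $\epsilon\cdot\val/(2m^2n^2)$. We find such an outcome by trying all of them, and move to it. After at most $2m^2n^2(\alpha+\epsilon)/\epsilon$ steps we reach an assignment of cost at most $(\alpha+\epsilon)\val$. The approximation ratio is at most $(\alpha+\epsilon)(1+\epsilon)<1.223$.
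\end{proof}

\section{Concluding Remarks and Open Questions}

We have lowered the approximation ratio for \WCT{} from $1.36+\epsilon$ to $1.223$. The improvement comes from choosing the exchanges of dependent rounding so that all prefixes of all machines are controlled together.

The exact approximability of the problem remains open. So does the integrality gap of the configuration LP, which we now know to lie between $1.08$ and $1.2228$. A natural next goal is the ratio $(1+\sqrt2)/2$ for arbitrary Smith ratios. Example~\ref{ex:half} shows that the probability in Lemma~\ref{lem:step}(iii) cannot be lowered while property~(ii) is kept, but steps of unequal lengths or a finer potential might help.

It would also be interesting to find balanced steps for objectives in which the size of a job depends on the machine, such as the sum of squared loads. Our exchanges rely on each job having a single weight.

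\appendix

\section{Dependent Rounding and Sums of Circuits}\label{app:step}

In this appendix we prove Lemma~\ref{lem:step}. A \emph{circuit} of an undirected graph is the edge set of a simple cycle. A \emph{cut} is the set of edges with exactly one endpoint in a given set of vertices. We use two known theorems.

\begin{theorem}[Seymour~\cite{Seymour}]\label{thm:seymour}
A nonnegative vector $u$ on the edges of a graph is a nonnegative linear combination of indicator vectors of circuits if and only if
\begin{equation}\label{eq:cut}
u_e\le u(D\setminus\{e\})\qquad\text{for every cut $D$ and every }e\in D .
\end{equation}
\end{theorem}

\begin{theorem}[Gr\"otschel, Lov\'asz and Schrijver~{\cite[Section~6.5]{GLS}}]\label{thm:GLS}
Let $P\subseteq\mathbb{R}^d$ be a polytope that is defined by rational inequalities of polynomial encoding length and has a polynomial-time separation algorithm. Any given rational point of $P$ can be written in polynomial time as a convex combination of at most $d+1$ vertices of $P$.
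\end{theorem}

\subsection{The Exchange Graph Satisfies the Cut Condition}

Fix a state $y$ that has a fractional entry. Its \emph{exchange graph} has a root $r$ and one vertex for each job that has a fractional entry. For each machine $i$ with $k\ge1$ fractional entries, let $j_1,\dots,j_k$ be the corresponding jobs, in the order of the list of machine $i$. We add:
\begin{itemize}
\item vertices $v_{i1},\dots,v_{ik}$, which form the \emph{chain} of machine $i$;
\item a \emph{job edge} $\{j_s,v_{is}\}$ for each $s\in[k]$;
\item a \emph{chain edge} $f_{is}=\{v_{is},v_{i,s+1}\}$ for each $s\in[k]$, where $v_{i,k+1}=r$.
\end{itemize}
The chain edges form a tree, and the job edges correspond to the fractional entries. Every job vertex has at least two edges, and they lead to different chains. Define
\[
u_e=\begin{cases}1&\text{if $e$ is a job edge, or $e=f_{i1}$ for some $i$,}\\ 1/2&\text{if $e=f_{is}$ with $s\ge2$.}\end{cases}
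\]

\begin{lemma}\label{lem:cut}
The vector $u$ satisfies~\eqref{eq:cut}.
\end{lemma}

\begin{proof}
All values of $u$ are $1/2$ or $1$, so~\eqref{eq:cut} holds for every cut with at least three edges. Let $U$ be a nonempty set of vertices with $r\notin U$, and suppose that its cut $D$ has at most two edges. We show that $D$ consists of two edges of equal value. Every chain that meets $U$ has a chain edge in $D$, because it leads to $r$. So $U$ meets at most two chains.

\begin{description}
\item[Case 1: $U$ meets no chain.] Then $U$ consists of jobs, and all their edges are in $D$. There are at least two such edges, and each has value $1$.

\item[Case 2: $U$ meets exactly one chain.] Let it be the chain of machine $i$, and let $q\ge1$ be the number of its vertices in $U$. Consider one of these vertices and the job $j$ adjacent to it. If $j\notin U$, the edge between them is in $D$. If $j\in U$, then $j$ has an edge to another chain, and that edge is in $D$. The $q$ jobs are distinct, so $D$ contains at least $q$ job edges. It also contains a chain edge. Hence $q=1$, and $D$ contains exactly one chain edge. The only vertex of the chain that has just one chain edge is $v_{i1}$. So $D$ consists of $f_{i1}$ and a job edge, both of value $1$.

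\item[Case 3: $U$ meets exactly two chains.] Then $D=\{f_{is},f_{i's'}\}$ with $i\ne i'$. The set $U$ contains exactly the first $s$ vertices of one chain and the first $s'$ vertices of the other. No job edge is cut. Thus each of these vertices is adjacent to a job in $U$, and each job in $U$ has all its neighbors among these vertices. Such a job has at least two neighbors and at most one in each chain, so it has exactly one in each. Therefore both $s$ and $s'$ equal the number of jobs in $U$, and the two edges of $D$ have the same value.\qedhere
\end{description}
\end{proof}

\subsection{A Random Circuit Gives a Balanced Step}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
By Theorem~\ref{thm:seymour} and Lemma~\ref{lem:cut}, we can write $u=\sum_K\mu_K\chi_K$, where $K$ ranges over the circuits of the exchange graph and $\mu_K\ge0$.

Such a representation, with polynomially many nonzero terms, can be found in polynomial time. To see this, let $P$ be the polytope of nonnegative vectors that satisfy~\eqref{eq:cut} and whose coordinates sum to one. By Theorem~\ref{thm:seymour}, each vertex of $P$ has the form $\chi_K/|K|$. To separate over $P$, compute for each edge $e$ a minimum cut between its endpoints in the graph without $e$. Now apply Theorem~\ref{thm:GLS} to the multiple of $u$ that lies in $P$.

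Let $\theta=1/\sum_K\mu_K$. The chain edges form a tree, so every circuit contains a job edge. There are at most $mn$ job edges, each of value $1$. Hence $\theta\ge1/(mn)$.

Pick the circuit $K$ with probability $\theta\mu_K$, and pick one of its two directions uniformly at random. Each edge $e$ is then traversed in each direction with probability $\theta u_e/2$. If a job edge is traversed from its job to its chain, add $\delta$ to the corresponding entry. If it is traversed the other way, subtract $\delta$. Call the result $y'$.

The circuit leaves each job vertex as often as it enters it, so the total of every job is preserved. No entry becomes negative, because every fractional entry is at least $\delta$. Thus $y'$ is a state. Properties (i) and~(ii) hold by construction, since job edges have value $1$.

For~(iii), let a prefix of machine $i$ contain exactly $s\ge2$ jobs with fractional entries. The cut of $\{v_{i1},\dots,v_{is}\}$ consists of the job edges of these entries and the chain edge $f_{is}$. The circuit leaves this vertex set as often as it enters it. So the sum over the prefix changes by $+\delta$ if $f_{is}$ is traversed towards the root, by $-\delta$ if it is traversed away from the root, and not at all otherwise. Each of the first two events has probability $\theta/4$.
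\end{proof}

\section{Useful Lemmas}\label{app:lemmas}

\begin{lemma}\label{lem:subadd}
Let $\delta>0$ and $\Delta H(t)=\frac12\big(H(t+\delta)+H(t-\delta)\big)-H(t)$. For all $s,t\ge\delta$ we have $\Delta H(s+t)\le\Delta H(s)+\Delta H(t)$.
\end{lemma}

\begin{proof}
Let $g(t)=\min\{1,t/c\}$ for all real $t$, and let $g_\xi(t)=g(t+\xi)+g(t-\xi)$. Since $H''=g$ on $[0,\infty)$, Taylor's formula gives
\[
\Delta H(t)=\frac12\int_0^\delta(\delta-\xi)\,g_\xi(t)\,d\xi\qquad\text{for }t\ge\delta .
\]
So it suffices to show that $g_\xi(s+t)\le g_\xi(s)+g_\xi(t)$ for $0\le\xi\le\delta$.

If $2\xi\ge c$, then all values of $g_\xi$ on $[\xi,\infty)$ lie in $[1,2]$, and the inequality follows. If $2\xi<c$, then $g_\xi(0)=\xi/c-\xi/c=0$. The function $g_\xi$ is concave, and a concave function that vanishes at zero is subadditive on $[0,\infty)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:num}]
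(a) By~\eqref{eq:GH},
\[
G(t)-H(t)+t^2-\tau t=H(t)-(\tau-c)t+\gamma-c^2/3 .
\]
The right-hand side is convex. Its derivative vanishes at $t_0=\sqrt{2c(\tau-c)}=\sqrt{0.1885}<0.435<c$, where $H(t_0)=(\tau-c)t_0/3$. So its minimum is
\[
\gamma-\frac{c^2}3-\frac23(\tau-c)t_0>0.0421-\frac23\cdot0.145\cdot0.435=0.0421-0.04205>0 .
\]

(b) First let $t\le h$. Then $t^2-\tau t\le(1-\tau/h)t^2\le0.04\,t^2$. The ratio $H(t)/t^2=\int_0^1(1-\xi)H''(\xi t)\,d\xi$ is non-decreasing in $t$, and $H(h)<0.1402<0.21\,h^2$. So $H(t)\le0.21\,t^2$. Both bounds are at most $(\alpha-1)t^2$.

Now let $t\ge h$, and write $R(t)$ for the right-hand side of~(b). Then
\[
R(t)=1.4456\,t^2-2.005392\,t+0.82221072 ,
\]
and therefore
\begin{align*}
R(t)-(t^2-\tau t)&\ge0.4456\,t^2-1.2104\,t+0.8222,\\
R(t)-H(t)&\ge0.9456\,t^2-1.6804\,t+0.7517 .
\end{align*}
Both quadratics are positive, because their discriminants are negative:
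\[
1.2104^2<1.4652<4\cdot0.4456\cdot0.8222,\qquad
1.6804^2<2.83<4\cdot0.9456\cdot0.7517 .
\]

(c) We have $\alpha(2h-h^2)=1.2228\cdot0.9676=1.18318128>1.183=1+\gamma$.
\end{proof}

\end{document}
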